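\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{sectsty}
\sectionfont{\centering}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\bs}{\mathbf s}

\title{\textbf{AN ENUMERATIVE MIRROR THEOREM:\\ MIRROR MAPS AS ZETA FUNCTIONS\\ OF RATIONAL CURVES}}
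\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a smooth anticanonical divisor in a flag variety $X=G/P$, for instance a quintic threefold in $\PP^4$. We perturb the equations of rational curves on $D$ one Taylor coefficient at a time. We prove that, with general incidence conditions, the perturbed equations have finitely many solutions in every degree, all of them transversal, including the multiple covers. The mirror map of $D$, its instanton series, and the theta functions of the Gross--Siebert ring $R(X,D)$ are then given by Euler products over the primitive solutions. The exponents in these products are cardinalities of finite sets of rational curves, and they satisfy log-concavity inequalities. The results extend to a class of Calabi--Yau and Fano complete intersections which includes all those in projective space. The last section treats the plane cubic and the quintic.
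\end{abstract}

\tableofcontents

\section{Introduction}

Gross and Siebert \cite{GS} attach to a log Calabi--Yau pair $(X,D)$ a ring $R(X,D)$, with a basis of theta functions and with punctured Gromov--Witten invariants as structure constants. When $D$ is smooth the basis is $\vartheta_0,\vartheta_1,\dots$. In this case Wang \cite{Wa} reduced the structure constants to two-pointed relative invariants, and related some of these to the invariants behind the mirror map of the local Calabi--Yau manifold $K_X$. By Gr\"afnitz--Ruddat--Zaslow \cite{GRZ} and You \cite{Yo}, $\vartheta_1$ is essentially that mirror map.

The local mirror map is the first of several series which mirror symmetry attaches to $(X,D)$. Next comes the mirror map of the compact Calabi--Yau manifold $D$, and then its instanton series. For the quintic the mirror map is $q=t+770t^2+\cdots$. Its coefficients are known to be positive integers, by arithmetic and analytic arguments \cite{LY,KR1,KR2}, and it is natural to ask what they count. The available geometric descriptions are virtual, because the spaces of rational curves on $D$ have components of excess dimension. In this paper we show that, for a flag variety $X=G/P$, all these series come from one set of actual curves.

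Choose a very general anticanonical section
\[
s_\lambda\in H^0(X,-K_X)\qquad\text{for each rational number }0<\lambda<1,
\]
and write $\bs=(s_\lambda)$. If $f:\PP^1\to X$ has anticanonical degree $d>0$, then $f^*s_\lambda$ is a polynomial of degree at most $d$ in the coordinate $z$, defined up to a scalar. We call $f$ an \emph{$\bs$-curve} if
\begin{equation}\label{eq:scurve}
[z^j]\,f^*s_{j/d}=0\qquad\text{for all }0<j<d,
\end{equation}
where $[z^j]$ denotes the coefficient of $z^j$. We identify $f(z)$ with $f(cz)$ for $c\in\CC^*$. We say that $f$ goes \emph{from $A$ to $B$} if $f(0)\in A$ and $f(\infty)\in B$.

If all the $s_\lambda$ were equal to the equation $s$ of $D$, then \eqref{eq:scurve} would read $f^*s=a+bz^d$. A solution with exactly one end on $D$ would be maximally tangent to $D$, and a solution with both ends on $D$ would lie in $D$. So \eqref{eq:scurve} perturbs both of these classical problems.

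The cover $f(z^m)$ is an $\bs$-curve if and only if $f$ is one. We call an $\bs$-curve \emph{primitive} if it is not such a cover with $m>1$. Our first result is the following (see Theorem \ref{thm:count}).

\begin{theorem}\label{thm:A}
Let $A,B\subset X$ be very general translates of pure-dimensional subvarieties with $\dim A+\dim B=\dim X$. In every class $\beta$ there are finitely many $\bs$-curves from $A$ to $B$. Each of them, primitive or not, is a transversal solution of its equations. The number $\nu_\beta(A,B)$ of primitive ones depends only on $\beta$ and on the classes of $A$ and $B$.
\end{theorem}

We can therefore form the zeta function
\[
\zeta_{A,B}(t):=\prod_{\substack{f\text{ primitive $\bs$-curve}\\ \text{from $A$ to $B$}}}\frac1{1-t^{[f]}}
=\prod_\beta(1-t^\beta)^{-\nu_\beta(A,B)} .
\]
Let $\ell_a$ be the Schubert lines, whose classes form a basis of $H_2(X,\mathbb Z)$, and put $t_a=t^{\ell_a}$. Let $q_a=q_a(t)$ be the mirror map of $D$, recalled in \S\ref{subsec:QL}. The instanton numbers of $D$ are defined from its genus zero Gromov--Witten invariants by
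\[
\langle A,B\rangle^D_\beta=\sum_{m\mid\beta}\frac1m\,n_{\beta/m}(A,B).
\]
If $D$ is a threefold and $A,B$ are divisors, then $n_\beta(A,B)=(A\cdot\beta)(B\cdot\beta)\,n_\beta$, where $n_\beta$ is the usual instanton number. The main theorem is proved in \S\ref{subsec:main}.

\begin{theorem}\label{thm:B}
Let $D$ be a smooth anticanonical divisor in $X=G/P$.
\begin{enumerate}
\item The mirror map of $D$ is
\[
q_a=t_a\,\zeta_{\ell_a,D}(t).
\]
\item Let $A,B\subset X$ be subvarieties in general position whose codimensions add up to $\dim D-1$, and let $c\in H_2(X,\mathbb Z)$ be the class of $A\cap B\cap D$. Then
\[
q^{c}\prod_\beta(1-q^\beta)^{-n_\beta(A,B)}=t^{c}\,\zeta_{A\cap D,\,B\cap D}(t).
\]
\end{enumerate}
\end{theorem}

By (1), the coefficient of $t^\beta$ in $q_a/t_a$ is the number of multisets of primitive $\bs$-curves from $\ell_a$ to $D$ with total class $\beta$. This explains integrality and positivity together. It also gives the stronger fact that the exponents in the product expansion are non-negative integers.

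The curves through a point give the intrinsic mirror ring.

\begin{theorem}\label{thm:C}
Suppose $\dim X\ge2$, and specialize the coefficients of $R(X,D)$ by $t^\beta\mapsto T^{D\cdot\beta}$. For all $p\ge1$,
\[
\vartheta_p=\Big[\,\vartheta_1^{\,p}\prod_f\big(1-(T/\vartheta_1)^{D\cdot[f]}\big)^p\Big]_+ .
\]
Here $f$ runs over the primitive $\bs$-curves starting at a very general point of $X$, and $[\ \cdot\ ]_+$ is the polynomial part in $\vartheta_1$.
\end{theorem}

Theorems \ref{thm:A} and \ref{thm:B} are proved for all Calabi--Yau complete intersections satisfying Assumption \ref{ass}. For Fano complete intersections satisfying it, the two-pointed invariants of anticanonical degree at least $2$ are themselves numbers of $\bs$-curves (Corollary \ref{cor:enum}). The numbers $\nu_\beta$ are log-concave in the codimension of the constraints (Corollary \ref{cor:lc}). The following consequence of the method does not need Assumption \ref{ass}.

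\begin{corollary}\label{cor:D}
Let $Y\subset G/P$ be a smooth complete intersection of nef divisors $L_1,\dots,L_k$, and put $L_0=-K_{G/P}-\sum_{i=1}^k L_i$. If $L_0$ is nef, then $\log(q_a/t_a)$ has non-negative coefficients. If $L_0$ is ample, then $\langle A,B\rangle^Y_\beta\ge0$ for all Schubert classes $A,B$ and all $\beta$ with $L_0\cdot\beta\ge2$.
\end{corollary}

\begin{remark}
The closest earlier work is due to Jinzenji \cite{Ji1,Ji2}. He expressed the mirror map and the two-pointed invariants of a projective hypersurface as intersection numbers on a space of two-pointed quasimaps. That space is toric, and its Chow ring is computed in \cite{Sa}. Related virtual interpretations are given in \cite{CZ,CK}. For $X=\PP^n$ our classes $H_j$ come from Jinzenji's space, and Theorem \ref{thm:comp} is a form of his formula. Jockers and Mayr \cite{JM} expressed the quintic mirror map through integer BPS indices of a three-dimensional gauge theory. The main new ingredient here is the perturbation \eqref{eq:scurve} together with its transversality, which turns intersection numbers into cardinalities. One step uses the absence of affine lines through a general point of a log Calabi--Yau variety. The same fact underlies the naive counts of Keel--Yu \cite{KY} and Mandel \cite{Ma}.
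\end{remark}

\begin{remark}
The $\bs$-curves lie in $X$ and not in $D$. We make no claim about Clemens' conjecture, or about the signs of the individual instanton numbers of a Calabi--Yau manifold. The proofs use the homogeneity of $X$ in an essential way.
\end{remark}

\noindent\textbf{Notations:} We work over $\CC$, and cohomology has rational coefficients. Subvarieties are reduced and pure-dimensional. We put $n=\dim X$ and $x_+=\max(x,0)$. Sums over $\beta$ run over the non-zero effective classes of $X$. An invariant of $Y\subset X$ in class $\beta$ means the sum over the classes of $Y$ which map to $\beta$.

\section{Preliminaries and review}

\subsection{Two-pointed stable maps to flag varieties}

Let $X=G/P$ with $G$ connected and semisimple. The basis $\omega_a$ of $\operatorname{Pic}X$ dual to the $\ell_a$ consists of globally generated line bundles. These generate the monoid of nef line bundles, and every ample line bundle is very ample. We have
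\[
-K_X=\sum_a n_a\omega_a\qquad\text{with all }n_a\ge2 .
\]

Let $M_\beta=\overline{\mathcal M}_{0,2}(X,\beta)$, with markings called $0$ and $\infty$. It is a smooth irreducible proper Deligne--Mumford stack of dimension $n-K_X\cdot\beta-1$, and its boundary has normal crossings \cite{FP,KP}. The complement of the boundary is $M_\beta^\circ=[\Mor_\beta/\Gm]$, where $\Mor_\beta$ is the variety of maps $\PP^1\to X$ of class $\beta$.

For a splitting $\beta=\beta'+\beta''$ into non-zero effective classes, let
\[
\iota:\Delta_{\beta',\beta''}=M_{\beta'}\times_XM_{\beta''}\hookrightarrow M_\beta
\]
be the divisor of maps having a node which separates the markings, with class $\beta'$ on the side of $0$. By stability, different separating nodes of one map have different values of $-K_X\cdot\beta'$. So these divisors are smooth, and those with the same value of $-K_X\cdot\beta'$ are disjoint. For a line bundle $L$ on $X$ we have \cite[Corollary 1]{LP}
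\begin{align}
\psi_0+\psi_\infty&=\sum\Delta_{\beta',\beta''},\label{eq:LP1}\\
\ev_\infty^*L&=\ev_0^*L+(L\cdot\beta)\psi_0-\sum(L\cdot\beta'')\Delta_{\beta',\beta''}.\label{eq:LP2}
\end{align}

\subsection{Quasimaps}

\begin{definition}
A \emph{quasimap} $\phi$ consists of a map $h:\PP^1\to X$, possibly constant, and finitely many distinct \emph{base points} $y\in\Gm$, labelled by non-zero effective classes $\gamma_y$. Its class is $\beta=[h]+\sum\gamma_y$. For a nef line bundle $L$ and $s\in H^0(X,L)$ put
\[
\phi^*s=h^*s\cdot\prod_y(1-z/y)^{L\cdot\gamma_y}.
\]
This is a polynomial of degree at most $L\cdot\beta$, defined up to a scalar independent of $s$. The \emph{$L$-support} of $\phi$ is the set of $j$ such that $[z^j]\phi^*s\ne0$ for some $s$. It contains $0$ and $L\cdot\beta$, and it is \emph{full} if it contains all the integers in between.
\end{definition}

Given a stable map in $M_\beta$, let $C_1,\dots,C_r$ be the chain of components leading from $0$ to $\infty$. Choose on each $C_l$ a coordinate in which the chain enters at $0$ and leaves at $\infty$. Replace each tree attached to the chain by a base point, labelled by the class of the tree. We obtain a chain of quasimaps $\phi_1,\dots,\phi_r$, called the \emph{spine}. Their classes $\beta_1,\dots,\beta_r$ are non-zero and add up to $\beta$.

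\subsection{Taylor coefficients as sections of line bundles}

Let $L$ be nef and let $0\le j\le L\cdot\beta$. Define a line bundle on $M_\beta$ by
\begin{equation}\label{eq:H}
H_j(L)=\ev_0^*L+j\psi_0-\sum(j-L\cdot\beta')_+\,\Delta_{\beta',\beta''}.
\end{equation}
Thus $H_0(L)=\ev_0^*L$, and \eqref{eq:LP2} gives $H_{L\cdot\beta}(L)=\ev_\infty^*L$ in cohomology.

Locally on $M^\circ_\beta$, choose a coordinate $z$ and an isomorphism $f^*L\cong\mathcal O((L\cdot\beta)\infty)$. Let $\eta$ be the value at $0$ of the section $1$. For $s\in H^0(X,L)$ the expression
\[
c_j(s)=\big([z^j]f^*s\big)\;\eta\otimes dz^{\otimes j}
\]
does not depend on the choices. It defines a section of $H_j(L)$ over $M^\circ_\beta$.

\begin{lemma}\label{lem:sections}
The section $c_j(s)$ extends to $M_\beta$. Consider a stable map with spine $\phi_1,\dots,\phi_r$, and put $b_l=L\cdot(\beta_1+\dots+\beta_l)$. If $b_{l-1}\le j\le b_l$, then $c_j(s)$ vanishes at this map if and only if $[z^{j-b_{l-1}}]\phi_l^*s=0$.
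\end{lemma}

\begin{proof}
Take any family $f$ of stable maps over $\CC[[\varpi]]$ with the given special fibre and with smooth generic fibre. Let $\epsilon_l$ be the order of the smoothing parameter of the node $C_l\cap C_{l+1}$. It is the intersection number of the family with the corresponding divisor $\Delta$. Put $\theta_l=\epsilon_1+\dots+\epsilon_{l-1}$. There is a coordinate $z$ on the generic fibre such that $z_l=\varpi^{\theta_l}z$ restricts to a coordinate on $C_l$ for every $l$.

On the generic fibre, regard $s\mapsto f^*s$ as a polynomial $F=\sum a_jz^j$ with coefficients in $H^0(X,L)^\vee\otimes\CC((\varpi))$. Scale it so that $a_0$ has valuation $0$. Then $\eta$ and $dz$ generate their line bundles over $\CC[[\varpi]]$.

Write $F=\varpi^{\kappa_l}F_l(z_l)$, with $F_l$ integral and with non-zero reduction $\overline F_l$. This reduction defines the same rational map to projective space as $f|_{C_l}$. So it is the vector polynomial of $f|_{C_l}$ times a scalar polynomial. To find the latter, take a section which does not vanish at the image of any node or marking. Its pull-back has no vertical zeros. Hence the number of its zeros specializing to a subcurve is the $L$-degree of that subcurve. The scalar polynomial therefore vanishes to order $b_{l-1}$ at $0$, to order $L\cdot\gamma_y$ at each base point $y$, and nowhere else. Up to a constant,
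\[
\langle\overline F_l,s\rangle=z_l^{\,b_{l-1}}\,\phi_l^*s\qquad\text{for all }s .
\]

It follows that $a_j$ has valuation at least $\kappa_l+j\theta_l$, with equality for $j=b_{l-1}$ and for $j=b_l$. Starting from $\kappa_1=0$, these equalities give
\[
\kappa_l+j\theta_l=\sum_{l'=1}^{r-1}(j-b_{l'})_+\,\epsilon_{l'}\qquad\text{for }b_{l-1}\le j\le b_l .
\]
The right side is the intersection number of the family with the divisor subtracted in \eqref{eq:H}. So $c_j(s)$ is regular along the family, and its special value is $[z^{j-b_{l-1}}]\phi_l^*s$ up to a unit. Since $M_\beta$ is smooth and the family was arbitrary, $c_j(s)$ has no poles.
\end{proof}

\begin{lemma}\label{lem:nef}
The line bundle $H_j(L)$ is semiample.
\end{lemma}

\begin{proof}
We may assume $L\cdot\beta>0$. Given a stable map, choose $l$ such that $b=b_{l-1}$ and $b'=b_l$ satisfy $b\le j\le b'$ and $b<b'$. By the convexity of $x\mapsto x_+$,
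\[
(b'-b)H_j=(b'-j)H_b+(j-b)H_{b'}+\Theta,
\]
where $\Theta$ is an effective combination of the $\Delta_{\beta',\beta''}$ with $b<L\cdot\beta'<b'$. The given map does not lie on $\Theta$. By Lemma \ref{lem:sections}, neither $c_b(s)$ nor $c_{b'}(s)$ vanishes there for general $s$.
\end{proof}

\subsection{Quantum Lefschetz}\label{subsec:QL}

From now on $L_1,\dots,L_k$ are nef line bundles such that $L_0=-K_X-\sum_{i\ge1}L_i$ is nef, and $Y\subset X$ is a smooth complete intersection of $L_1,\dots,L_k$. For a class $\beta$ we write $d_i=L_i\cdot\beta$ and $d=\sum_{i\ge0}d_i=-K_X\cdot\beta$.

A class $a\in H^*(M_\beta)$ defines an operator on $H^*(X)$ by $\Op(a)\gamma=\ev_{0*}(a\cdot\ev_\infty^*\gamma)$. Put
\[
\Pi_\beta(\hbar)=\prod_{i=1}^k\prod_{j=1}^{d_i}(\ev_0^*L_i+j\hbar),\qquad
I=1+\sum_\beta t^\beta\Op\Big(\frac{\Pi_\beta(\hbar)}{\hbar-\psi_0}\Big).
\]
By the string equation, $I(1)$ is the usual $I$-function of $Y$. It is homogeneous of degree $0$ if $t^\beta$ has degree $d_0\ge0$. Hence
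\[
I(1)=I_0(t)\big(1+\tau(t)/\hbar+O(\hbar^{-2})\big),\qquad\tau=\tau_0+\tau_2 .
\]
Here $\tau_0$ has values in $H^0(X)$ and involves only classes with $d_0=1$. The series $\tau_2$ has values in $H^2(X)$ and involves only classes with $d_0=0$. The \emph{mirror map} is $q^\beta=t^\beta e^{\tau_2\cdot\beta}$.

Let $\mathcal E_\beta$ be the vector bundle on $M_\beta$ whose fibre consists of the sections of $\bigoplus_{i\ge1}f^*L_i$ vanishing at the marking $0$. By \cite{KKP},
\begin{equation}\label{eq:KKP}
\langle\alpha,\gamma\rangle^Y_\beta=\int_X\alpha\cdot[Y]\cdot\Op\big(c_{\rm top}(\mathcal E_\beta)\big)\gamma
\qquad\text{for }\alpha,\gamma\in H^*(X).
\end{equation}

\begin{theorem}[{\cite[Theorem 2, Corollary 5 and \S9]{CG}}]\label{thm:CG}
There is a series $R^Y\in\operatorname{End}(H^*(X))[\hbar][[t]]$ such that $I=S^YR^Y$, where
\[
S^Y=e^{\tau/\hbar}\Big(1+\sum_\beta q^\beta\Op\Big(\frac{c_{\rm top}(\mathcal E_\beta)}{\hbar-\psi_0}\Big)\Big).
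\]
\end{theorem}

This is the Birkhoff factorization described after Corollary 5 of \cite{CG}. Indeed $I$ is the matrix of first derivatives of the hypergeometric modification at the origin. By the string and divisor equations, $S^Y$ is the matrix of first derivatives of the twisted $J$-function at $\tau$.

\section{The main transversality theorem}

Throughout this section we assume the following.

\begin{assumption}\label{ass}
The line bundles $L_1,\dots,L_k$ are ample, $L_0$ is nef, and $L_1\cdot\ell_a\ge2$ for all $a$.
\end{assumption}

This holds for $k=1$ and $L_1=-K_X$. It also holds for every Calabi--Yau or Fano complete intersection in projective space other than a linear subspace.

Choose sections $\bs=(s_{i,\lambda})$, with $s_{i,\lambda}\in H^0(X,L_i)$ for $1\le i\le k$ and $\lambda\in\QQ\cap(0,1)$. Let $\mathcal S_\beta\subset M_\beta$ be the common zero locus of the sections
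\[
c_j(s_{i,j/d_i}),\qquad 1\le i\le k,\quad 0<j<d_i .
\]
An \emph{$\bs$-curve} is a point of $\mathcal S_\beta\cap M^\circ_\beta$. The expected dimension of $\mathcal S_\beta$ is
\[
\delta=n+d_0+k-1 .
\]
Each $\beta$ involves finitely many of the sections. ``Very general'' means that we impose a dense open condition for each $\beta$.

Bertini's theorem does not apply directly, because the sections $c_j(s)$ have common zeros. These occur where the support is not full. The main point is to bound the dimension of such loci and to determine when the bound is attained.

\subsection{A finite map}\label{subsec:finite}

For each $a$ choose $n_a$ general sections of $\omega_a$. Their divisors add up to a simple normal crossings divisor $E$ with $K_X+E\sim0$. Distribute these sections into $k+1$ groups whose products are sections $\sigma_i\in H^0(X,L_i)$, for $0\le i\le k$.

The variety $X\setminus E$ has a non-zero logarithmic form of top degree, so it is not covered by images of $\mathbb A^1$. Fix $x\in X\setminus E$ not lying on the image of any non-constant map $\mathbb A^1\to X\setminus E$.

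Let $\widehat X\subset\prod_aH^0(X,\omega_a)^\vee$ be the closed multicone over $X$, and fix a lift $\hat x$ of $x$. Rescale the chosen sections to take the value $1$ at $\hat x$. Let $Q_\beta$ be the affine variety of polynomial maps
\[
F=(F_a):\mathbb A^1\to\widehat X,\qquad F(0)=\hat x,\quad\deg F_a\le\omega_a\cdot\beta .
\]
A quasimap $\phi$ of class $\beta$ with $h(0)=x$ gives such an $F$, and is determined by it. Put $\Phi_i(F)=\sigma_i(F)$. This is a polynomial of degree at most $d_i$ with constant term $1$, equal to $\phi^*\sigma_i$ when $F$ comes from $\phi$.

\begin{lemma}\label{lem:finite}
The morphism $\Phi=(\Phi_0,\dots,\Phi_k):Q_\beta\to\mathbb A^d$ is finite.
\end{lemma}

\begin{proof}
Rescaling $z$ makes $\mathcal O(Q_\beta)$ a positively graded ring, and the coordinates of $\Phi$ are homogeneous of positive degree. So it is enough to show that their only common zero is the constant map $\hat x$.

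At a common zero every $\sigma_i(F)$ equals $1$, so each of its factors is a non-zero constant. Then $F$ defines a map $\mathbb A^1\to X\setminus E$ through $x$, which must be constant. Thus each $F_a$ is a scalar polynomial times $\hat x_a$. That polynomial is $1$, since the factors are constant.
\end{proof}

Let $\Mor_{\beta,x}\subset Q_\beta$ be the variety of maps with $f(0)=x$. It is smooth of pure dimension $d$.

\begin{lemma}\label{lem:etale}
Suppose $m$ divides $\beta$. For general $h\in\Mor_{\beta/m,x}$, the restriction of $\Phi$ to $\Mor_{\beta,x}$ is \'etale at $f(z)=h(z^m)$.
\end{lemma}

\begin{proof}
Let $g$ be a map with $g(0)=x$ such that $g^*E$ is reduced and contained in $\Gm$. A tangent vector at $g$ lies in the kernel of $d\Phi$ exactly when it does not move the points of $g^*E$. So this kernel is the space of sections of $g^*T_X(-\log E)$ vanishing at $0$. This bundle has degree $0$. Hence $\Phi$ is \'etale at $g$ if and only if the bundle is trivial.

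By Lemma \ref{lem:finite} for the class $\beta/m$, a general $h$ has $h^*E$ reduced and contained in $\Gm$, and $\Phi$ is \'etale at $h$. So $h^*T_X(-\log E)$ is trivial. The property of $h^*E$ and the triviality both pass to $f$.
\end{proof}

\subsection{Quasimaps with missing coefficients}

Fix the class of $h$ and the labels of the base points. The corresponding quasimaps are parametrized by the product of $\Mor_{[h]}$ with a configuration space of $\Gm$.

\begin{proposition}\label{prop:sparse}
Let $Z$ be an irreducible, locally closed, $G$-invariant family of quasimaps of class $\beta\ne0$. Suppose that its members have the same $L_i$-support $J_i$, for each $1\le i\le k$. Then
\[
\dim Z\le n+d_0+\sum_{i=1}^k(|J_i|-1).
\]
If equality holds, there is an integer $m\ge1$ such that every member of $Z$ has no base points and has the form $h(z^m)$, where all the $L_i$-supports of $h$ are full. Moreover $m=1$ if $d_0>0$.
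\end{proposition}

\begin{proof}
\textbf{Step 1: the inequality.} By homogeneity, the members of $Z$ starting at $x$ form a variety of pure dimension $\dim Z-n$. Let $Z'$ be one of its components. The map $\Phi$ sends $Z'$ to the affine space $\mathbb A_J$ of tuples in which $\Phi_i$ is supported on $J_i$ for all $i\ge1$. The fibres are finite by Lemma \ref{lem:finite}. Since $\dim\mathbb A_J=d_0+\sum(|J_i|-1)$, the inequality follows.

From now on assume that equality holds. Then $Z'$ dominates $\mathbb A_J$.

\medskip
\textbf{Step 2: base points and covers.} For a general point of $\mathbb A_J$, the product $\Phi_0\cdots\Phi_k$ has $d$ simple roots, by Bertini's theorem. A base point with label $\gamma$ would give a root of multiplicity at least $-K_X\cdot\gamma\ge2$. So there are no base points.

Let $m=\gcd J_1$. Since $L_1$ is very ample, every member of $Z$ has the form $h(z^m)$. Then $\Phi_0$ is a polynomial in $z^m$. It is also general of degree $d_0$, so $m=1$ if $d_0>0$. The family of the maps $h$ has supports $J_i/m$ and again satisfies the equality. We may thus assume $\gcd J_1=1$, and we must show that all the $J_i$ are full.

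\medskip
\textbf{Step 3: a set of independent roots.} Choose $a$ with $\omega_a\cdot\beta>0$. By Assumption \ref{ass} we can write $\sigma_1=uu'v$, where $u$ and $u'$ are two of the chosen sections of $\omega_a$. For general $f\in Z'$ denote the pull-backs of $u,u',v$ by $U,U',V$.

Let $W$ be the span of the $z^j$ with $j\in J_1$, and put $N=\dim W-1$. Both $uu'v$ and $u^2v$ are sections of $L_1$, so
\[
UU'V\in W,\qquad U^2V\in W .
\]
These two polynomials are linearly independent, because $U$ and $U'$ are non-constant and have no common root. Therefore the roots of $UV$ impose at most $N-1$ conditions on $W$. In particular $N\ge2$.

As $\gcd J_1=1$, the linear system $W$ maps $\PP^1$ birationally onto a non-degenerate curve in $\PP^N$. The polynomial $\Phi_1=UU'V$ defines a general hyperplane section of this curve. By the general position theorem \cite[Chapter III, \S1]{ACGH}, any $N$ or fewer of its roots impose independent conditions on $W$. It follows that $UV$ has at most $N-1$ roots, and that they impose independent conditions.

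\medskip
\textbf{Step 4: the supports are full.} At a general point the map $Z'\to\mathbb A_J$ is \'etale. So $\Phi_1$ can be varied in any direction $\dot\Phi_1\in W$ with $\dot\Phi_1(0)=0$. A root $y$ then moves with velocity $-\dot\Phi_1(y)/\Phi_1'(y)$.

By Step 3 we can prescribe the values of $\dot\Phi_1$ at the roots of $UV$ freely. The condition at $0$ is arranged by subtracting a multiple of $\Phi_1$. Hence the roots of $UV$ vary independently on $Z'$.

For each $b$, the product $uv$ has a factor $u_b$ which is a chosen section of $\omega_b$. We conclude that $(f^*u_b)_b$ is a general tuple of polynomials of degrees $\omega_b\cdot\beta$ with constant term $1$. Now $\prod_bu_b^{L_i\cdot\ell_b}$ is a section of $L_i$. No coefficient of its pull-back vanishes for a general tuple, as one sees from the tuple $((1+z)^{\omega_b\cdot\beta})_b$. So $J_i$ is full.
\end{proof}

\subsection{The main counting formula}

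Let $\mathcal S_\beta^{\rm reg}$ be the open locus of $\bs$-curves at which the differentials of the equations are linearly independent. It is smooth of dimension $\delta$, or empty. Put $\ev=(\ev_0,\ev_\infty)$.

\begin{proposition}\label{prop:reg}
For general $\bs$, the set $\ev(\mathcal S_\beta\setminus\mathcal S^{\rm reg}_\beta)\subset X\times X$ has dimension less than $\delta$.
\end{proposition}

\begin{proof}
\textbf{Step 1: a dimension count for spines.} Stratify the spaces of quasimaps by their supports, and take irreducible components. In each class this gives finitely many families, all invariant under $G\times\Gm$. Every spine lies in one of finitely many varieties
\[
Z=Z_1\times_X\dots\times_XZ_r ,
\]
where each $Z_l$ is such a family, with supports $J_{i,l}$. By homogeneity and Proposition \ref{prop:sparse},
\[
\dim Z=\sum_l\dim Z_l-(r-1)n\le n+d_0+\sum_{i,l}(|J_{i,l}|-1).
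\]

Fix a point of $Z$ and an index $i$. By Lemma \ref{lem:sections}, the linear condition $c_j(s)=0$ on $s\in H^0(X,L_i)$ is non-trivial for exactly $\sum_l(|J_{i,l}|-1)-1$ values of $j$ with $0<j<d_i$. Different pairs $(i,j)$ involve different members of $\bs$. So the pairs consisting of a point of $Z$ and a choice of $\bs$ for which it is a solution form a vector bundle over $Z$. Counting dimensions, for general $\bs$ the solutions in $Z$ have dimension at most $n+d_0+k$.

The group $\Gm^r$ rescales the coordinates. It preserves the set of solutions and the map $\ev$, and it has finite stabilizers. So the image of the solutions under $\ev$ has dimension at most
\[
n+d_0+k-r=\delta-(r-1).
\]
The value $\delta$ can occur only if $r=1$ and equality holds in Proposition \ref{prop:sparse}.

\medskip
\textbf{Step 2: the remaining families.} It remains to consider
\[
Z^{(m)}=\{h(z^m):h\in\Mor_{\beta/m}\text{ has full supports}\},
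\]
where $m=1$ or $d_0=0$. This is an open subset of $\Mor_{\beta/m}$, so it is smooth and irreducible. The same is true of the vector bundle $\mathcal Z^{(m)}$ of pairs $(f,\bs)$ over it. We may assume that $\mathcal Z^{(m)}$ dominates the space of choices of $\bs$. Its general fibre then has dimension $\delta+1$.

We claim that the differentials of the equations on $\Mor_\beta$ are independent at a general point of $\mathcal Z^{(m)}$. Granting this, for general $\bs$ the solutions in $Z^{(m)}$ where they are dependent form a $\Gm$-invariant set of dimension at most $\delta$. Its image under $\ev$ has dimension less than $\delta$, as required.

\medskip
\textbf{Step 3: proof of the claim.} The $m$-th roots of unity fix $f$, and they act on the equation $c_j$ with weight $j$. So the differential of the equations is the direct sum of an invariant part and a moving part.

The invariant part is the differential of the equations for $h$ on $\Mor_{\beta/m}$. It is surjective at a general point of $\mathcal Z^{(m)}$, by generic smoothness of the projection to the space of choices of $\bs$.

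The moving part occurs only if $m>1$, and then $d_0=0$. Its source has dimension
\[
h^0(f^*T_X)-h^0(h^*T_X)=d-d/m .
\]
Its target consists of the equations with $m\nmid j$, whose number is also $d-d/m$. Its determinant depends only on $h$ and on the sections $s_{i,j/d_i}$ with $m\nmid j$. These sections are subject to no condition on $\mathcal Z^{(m)}$. So it suffices to find one choice of $h$ and of these sections with non-zero determinant.

Take $h\in\Mor_{\beta/m,x}$ general, and take $s_{i,j/d_i}=\sigma_i$ whenever $m\nmid j$. A moving section of $f^*T_X$ vanishes at $0$, so it is tangent to $\Mor_{\beta,x}$. With our choice, the moving part of the differential is therefore the moving part of $d\Phi$ at $f$. This is invertible by Lemma \ref{lem:etale}.
\end{proof}

For $\alpha,\gamma\in H^*(X)$ put
\[
w_\beta(\alpha,\gamma)=\int_{M_\beta}\ev_0^*\alpha\cdot\ev_\infty^*\gamma\cdot\prod_{i=1}^k\prod_{j=1}^{d_i-1}H_j(L_i).
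\]

\begin{theorem}\label{thm:count}
Let $\bs$ be very general, and let $A,B$ be very general translates of subvarieties whose codimensions add up to $\delta$. Then $\mathcal S_\beta\cap\ev^{-1}(A\times B)$ consists of finitely many $\bs$-curves, and it is cut out transversally. Let $\nu_\beta(A,B)$ be the number of primitive ones. Then
\[
w_\beta(A,B)=\begin{cases}
\displaystyle\sum_{m\mid\beta}\frac1m\,\nu_{\beta/m}(A,B)&\text{if }d_0=0,\\[3ex]
\nu_\beta(A,B)&\text{if }d_0>0 .
\end{cases}
\]
In particular, if $L_0=0$ then $\sum_\beta w_\beta(A,B)t^\beta=\log\zeta_{A,B}(t)$.
\end{theorem}

\begin{proof}
Apply Kleiman's transversality theorem to the action of $G\times G$ on $X\times X$. By Proposition \ref{prop:reg}, the preimage of $A\times B$ in $\mathcal S_\beta$ lies in $\mathcal S^{\rm reg}_\beta$. It is finite and transversal, and it maps to the smooth locus of $A\times B$. By Step 1 of the last proof, it lies in the union of the families $Z^{(m)}$.

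The equations are sections of the line bundles $H_j(L_i)$ on the proper stack $M_\beta$. So $w_\beta(A,B)$ is the sum of $1/|\operatorname{Aut}f|$ over the solutions. A solution in $Z^{(m)}$ is the $m$-fold cover of a primitive $\bs$-curve from $A$ to $B$, and it has $m$ automorphisms. Conversely, every such cover of class $\beta$ is a solution. Finally, only $m=1$ occurs if $d_0>0$.
\end{proof}

By M\"obius inversion, $\nu_\beta(A,B)$ depends only on the classes of $A$ and $B$. This proves Theorem \ref{thm:A}. The substitution $z\mapsto1/z$, $\lambda\mapsto1-\lambda$ shows that $\nu_\beta(A,B)=\nu_\beta(B,A)$.

\begin{corollary}\label{cor:lc}
For nef divisors $A,B$ on $X$, the sequence $\nu_\beta(A^p,B^{\delta-p})$, $0\le p\le\delta$, is log-concave and has no internal zeros.
\end{corollary}

\begin{proof}
The primitive curves which are counted lie in $Z^{(1)}$. Let $\Gamma$ be the $\delta$-cycle on $X\times X$ swept out by the solutions in $Z^{(1)}/\Gm$. The sequence consists of the degrees of $A^p\boxtimes B^{\delta-p}$ on $\Gamma$.

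Since $\mathcal Z^{(1)}$ is irreducible, monodromy in $\bs$ permutes the components of its general fibre transitively. So these components contribute the same homology class to $\Gamma$. Thus $[\Gamma]$ is zero or a positive multiple of the class of an irreducible variety. Now apply the Khovanskii--Teissier inequalities \cite[\S1.6]{La}.
\end{proof}

\section{A general comparison with Gromov--Witten invariants}

\subsection{Basic setup}

We return to the setting of \S\ref{subsec:QL}, without Assumption \ref{ass}. Put
\[
e_\beta=\prod_{i=1}^k\prod_{j=1}^{d_i}H_j(L_i),\qquad
\frac{\Pi_\beta(\hbar)-\Pi_\beta(\psi_0)}{\hbar-\psi_0}=\sum_{l\ge0}\rho_{\beta,l}\,\hbar^l .
\]

Consider a divisor $\Delta=\Delta_{\beta',\beta''}$. Let $\psi'$ be the class $\psi_\infty$ of its first factor, and let $\psi''$ be the class $\psi_0$ of its second factor. Then $\Delta|_\Delta=-\psi'-\psi''$. The other separating divisors which meet $\Delta$ restrict to the separating divisors of the two factors.

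Put $b=L\cdot\beta'$. By \eqref{eq:LP1}, \eqref{eq:LP2} and \eqref{eq:H}, the restriction of $H_j(L)$ to $\Delta$ is $H_j(L)$ of the first factor if $j\le b$. It is $H_{j-b}(L)$ of the second factor if $j\ge b$. Hence
\begin{equation}\label{eq:mult}
e_\beta|_\Delta=e_{\beta'}\boxtimes e_{\beta''}.
\end{equation}
By flat base change we also have $\Op(\iota_*(a'\boxtimes a''))=\Op(a')\Op(a'')$.

\begin{lemma}\label{lem:tele}
In $H^*(M_\beta)$ we have
\[
\Pi_\beta(\psi_0)=e_\beta+\sum_{\beta'+\beta''=\beta}\ \sum_{l\ge0}\iota_*\big(e_{\beta'}(-\psi_\infty)^l\boxtimes\rho_{\beta'',l}\big).
\]
\end{lemma}

\begin{proof}
For $0\le a\le d$, define $H_j^{(a)}(L)$ by \eqref{eq:H}, keeping only the divisors with $-K_X\cdot\beta'\le a$. Let $e^{(a)}$ be the corresponding product. Then $e^{(0)}=\Pi_\beta(\psi_0)$ and $e^{(d)}=e_\beta$.

Let $\Delta=\Delta_{\beta',\beta''}$ with $-K_X\cdot\beta'=a$, and put $b=L\cdot\beta'$. For $j\le b$, both $H_j^{(a-1)}(L)$ and $H_j^{(a)}(L)$ restrict to $H_j(L)$ of the first factor. For $j>b$, the relations \eqref{eq:LP1} and \eqref{eq:LP2} on the first factor give
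\[
H_j^{(a-1)}(L)|_\Delta=\ev_{\rm node}^*L-(j-b)\psi',\qquad
H_j^{(a)}(L)|_\Delta=\ev_{\rm node}^*L+(j-b)\psi'' .
\]
Now expand $e^{(a-1)}$ using $H_j^{(a-1)}=H_j^{(a)}+\sum(j-L\cdot\beta')_+\Delta_{\beta',\beta''}$, where the sum is over $-K_X\cdot\beta'=a$. These divisors are disjoint, so
\[
e^{(a-1)}-e^{(a)}=\sum_{-K_X\cdot\beta'=a}\iota_*\Big(e_{\beta'}\cdot\frac{\Pi_{\beta''}(-\psi')-\Pi_{\beta''}(\psi'')}{-\psi'-\psi''}\Big).
\]
The quotient means the polynomial $\sum_l(-\psi')^l\rho_{\beta'',l}$. Summing over $a$ proves the lemma.
\end{proof}

\subsection{The main comparison}\label{subsec:main}

\begin{theorem}\label{thm:comp}
We have $\tau=\sum_\beta t^\beta\ev_{0*}e_\beta$. For all $\alpha,\gamma\in H^*(X)$,
\[
\int_Y\tau\,\alpha\,\gamma+\sum_\beta\langle\alpha,\gamma\rangle^Y_\beta\,q^\beta
=\sum_\beta t^\beta\int_{M_\beta}e_\beta\cdot\ev_0^*(\alpha\cdot[Y])\cdot\ev_\infty^*\gamma .
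\]
\end{theorem}

\begin{proof}
For $l\ge0$ define the operators
\begin{gather*}
S_l=\hbar^l+\sum_\beta t^\beta\Op\Big(\frac{e_\beta(-\psi_\infty)^l}{\hbar-\psi_0}\Big),\qquad
G_l=\sum_\beta t^\beta\Op\big(e_\beta(-\psi_\infty)^l\big),\\
R_l=\delta_{l,0}+\sum_\beta t^\beta\Op(\rho_{\beta,l}).
\end{gather*}
Write
\[
\frac{\Pi_\beta(\hbar)}{\hbar-\psi_0}=\sum_l\rho_{\beta,l}\,\hbar^l+\frac{\Pi_\beta(\psi_0)}{\hbar-\psi_0}
\]
and apply Lemma \ref{lem:tele}. This gives $I=\sum_lS_lR_l$, and the sum is finite in each degree $\beta$.

By \eqref{eq:LP1} we have $-\psi_\infty=\hbar-(\hbar-\psi_0)-\sum\Delta_{\beta',\beta''}$. Together with \eqref{eq:mult} this yields
\[
S_{l+1}=\hbar S_l-G_l-(S_0-1)G_l=\hbar S_l-S_0G_l .
\]
By induction on $l$ we get $I=S_0R$, with $R\in\operatorname{End}(H^*(X))[\hbar][[t]]$.

Compare this with Theorem \ref{thm:CG}. All four factors equal $1$ at $t=0$, so they are invertible. The operator $S_0^{-1}S^Y=R(R^Y)^{-1}$ is of the form $1+O(\hbar^{-1})$, and it is polynomial in $\hbar$ in each degree. Hence $S_0=S^Y$. Taking the coefficient of $\hbar^{-1}$ gives
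\begin{equation}\label{eq:coef}
\sum_\beta t^\beta\Op(e_\beta)\gamma=\tau\gamma+\sum_\beta q^\beta\Op\big(c_{\rm top}(\mathcal E_\beta)\big)\gamma .
\end{equation}
The bundle $\mathcal E_\beta$ is pulled back under the map forgetting the marking $\infty$. So the last sum vanishes for $\gamma=1$, which gives the formula for $\tau$. For the second formula, pair \eqref{eq:coef} with $\alpha\cdot[Y]$ and use \eqref{eq:KKP}.
\end{proof}

\begin{corollary}\label{cor:enum}
Suppose that Assumption \ref{ass} holds.
\begin{enumerate}
\item If $L_0=0$, then both formulas of Theorem \ref{thm:B} hold with $Y$ in place of $D$.
\item If $L_0$ is ample and $L_0\cdot\beta\ge2$, then $\langle A,B\rangle^Y_\beta=\nu_\beta(A\cap Y,B\cap Y)$ for subvarieties $A,B$ in general position whose codimensions add up to $\dim Y+L_0\cdot\beta-1$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $i\ge1$ we have $d_i>0$ and $H_{d_i}(L_i)=\ev_\infty^*L_i$. So Theorem \ref{thm:comp} reads
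\[
\log(q_a/t_a)=\sum_\beta w_\beta(\ell_a,Y)\,t^\beta,\qquad
\int_Y\tau AB+\sum_\beta\langle A,B\rangle_\beta^Y\,q^\beta=\sum_\beta w_\beta(A\cap Y,B\cap Y)\,t^\beta .
\]
In case (1) we have $\int_Y\tau AB=\log(q^c/t^c)$ and
\[
\sum_\beta\langle A,B\rangle_\beta^Y\,q^\beta=-\sum_\beta n_\beta(A,B)\log(1-q^\beta).
\]
Exponentiate and apply Theorem \ref{thm:count}. In case (2) we have $q=t$, and $\tau$ has no term in class $\beta$. Again Theorem \ref{thm:count} applies.
\end{proof}

The case $k=1$, $L_1=-K_X$ is Theorem \ref{thm:B}.

\begin{proof}[Proof of Corollary \ref{cor:D}]
By Lemma \ref{lem:nef}, the class $e_\beta$ is represented by an effective rational cycle. By Kleiman's theorem, its push-forward to $X\times X$ meets every subvariety of complementary dimension non-negatively. Hence $\log(q_a/t_a)=\tau_2\cdot\ell_a$ has non-negative coefficients. So does the right side of the second formula of Theorem \ref{thm:comp}, when $\alpha$ and $\gamma$ are Schubert classes. If $L_0$ is ample and $L_0\cdot\beta\ge2$, the coefficient of $t^\beta$ in that formula is $\langle\alpha,\gamma\rangle_\beta^Y$.
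\end{proof}

\subsection{The intrinsic mirror ring}

Let $k=1$, $L_1=-K_X$ and $Y=D$, with $\dim X\ge2$.

\begin{lemma}\label{lem:period}
We have $w_\beta(\pt,X)=(d-1)!\,\langle[\pt]\psi^{d-2}\rangle^X_\beta$.
\end{lemma}

\begin{proof}
After multiplication by $\ev_0^*[\pt]$, the class $H_j-j\psi_0$ is a combination of the divisors $\Delta_{\beta',\beta''}$ with $d'=-K_X\cdot\beta'<j$. On such a divisor the class $\ev_0^*[\pt]\,H_1\cdots H_{d'}$ is pulled back from $M_{\beta'}$. It vanishes, because $\dim M_{\beta'}=n+d'-1$.

So in the product $\ev_0^*[\pt]\,H_1\cdots H_{d-1}$ we may replace $H_j$ by $j\psi_0$, successively for $j=d-1,\dots,1$. The string equation finishes the proof.
\end{proof}

Let $N_{a,b}$ be the relative invariant of $(X,D)$ with contact orders $a$ and $b$ and a point constraint at the second marking, summed over curve classes. We use the following known description of $R(X,D)$, after the specialization $t^\beta\mapsto T^{D\cdot\beta}$.

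\begin{theorem}[{\cite[Theorem 1.1]{Wa}, \cite{Yo}}]\label{thm:You}
The assignment
\[
\vartheta_0\mapsto1,\qquad\vartheta_p\mapsto x^p+\sum_{b\ge1}b\,N_{p,b}\,T^{p+b}x^{-b}\quad(p\ge1)
\]
embeds $R(X,D)$ as a ring of Laurent series in $x^{-1}$. Under this embedding,
\[
\vartheta_1=x\,\exp\Big(\sum_\beta(d-1)!\,\langle[\pt]\psi^{d-2}\rangle^X_\beta\,(T/\vartheta_1)^{d}\Big),\qquad d=D\cdot\beta .
\]
\end{theorem}

Our $x$ is the $x^{-1}$ of \cite{Yo}. The last equation is the main formula there, with the relative mirror map substituted into it.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Lemma \ref{lem:period} and Theorem \ref{thm:count}, the last equation says that
\begin{equation}\label{eq:x}
x=\vartheta_1\prod_f\big(1-(T/\vartheta_1)^{D\cdot[f]}\big).
\end{equation}
The product $\vartheta_1\vartheta_p$ is $\vartheta_{p+1}$ plus a combination of lower theta functions. So $\vartheta_p$ is a polynomial in $\vartheta_1$. It differs from $x^p$ by a series in negative powers of $x$, and hence by a series in negative powers of $\vartheta_1$. Therefore $\vartheta_p=[x^p]_+$.
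\end{proof}

\section{Calculations for $(\PP^n,D)$}

Let $H$ be the hyperplane class, and let $e$ denote the usual degree of a curve. Put $\nu_e^{(p)}=\nu_e(H^{n-p},H^p)$ for $0\le p\le n$. Since $\langle[\pt]\psi^{(n+1)e-2}\rangle_e=(e!)^{-n-1}$, Lemma \ref{lem:period} gives
\[
\nu_e^{(0)}=\frac1{(n+1)e}\sum_{m\mid e}\mu(m)\,\frac{((n+1)e/m)!}{((e/m)!)^{n+1}} .
\]
This is the number of aperiodic necklaces with $e$ beads of each of $n+1$ colours, so it is positive. The symmetry $\nu_e^{(p)}=\nu_e^{(n-p)}$ and Corollary \ref{cor:lc} now imply the following.

\begin{corollary}
For every $e\ge1$ we have $0<\nu_e^{(0)}\le\nu_e^{(1)}\le\dots\le\nu_e^{(\lfloor n/2\rfloor)}$. In particular, every factor $(1-t^e)^{-1}$ occurs in the mirror map $q=t\prod_e(1-t^e)^{-(n+1)\nu_e^{(1)}}$.
\end{corollary}

\subsection{The plane cubic}

For $n=2$ we find $\nu_e^{(0)}=2,14,186,\dots$. With $t=T^3$, equation \eqref{eq:x} becomes
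\[
x=\vartheta_1-2t\vartheta_1^{-2}-13t^2\vartheta_1^{-5}-\cdots .
\]
Inverting this series and using Theorem \ref{thm:C}, we obtain
\begin{align*}
\vartheta_1&=x+2tx^{-2}+5t^2x^{-5}+\cdots,\\
\vartheta_2&=\vartheta_1^2=x^2+4tx^{-1}+14t^2x^{-4}+\cdots,\\
\vartheta_3&=\vartheta_1^3-6t=x^3+27t^2x^{-3}+\cdots .
\end{align*}
So $N_{1,2}=1$, $N_{2,1}=4$, $N_{1,5}=1$, $N_{2,4}=7/2$ and $N_{3,3}=9$. These agree with the values in \cite{Wa}. Here they come from two lines and fourteen conics through a point.

\subsection{The quintic threefold}

For $n=4$, Theorem \ref{thm:B} reads
\[
q=t\prod_{e\ge1}(1-t^e)^{-5\nu_e^{(1)}},\qquad
q^5\prod_{e\ge1}(1-q^e)^{-e^2n_e}=t^5\prod_{e\ge1}(1-t^e)^{-25\nu_e^{(2)}} .
\]
Here $\nu_e^{(1)}$ counts primitive $\bs$-curves from a line to a hyperplane, and $\nu_e^{(2)}$ counts those from a plane to a plane.

In degree one the numbers can be found directly. The space $M_1$ is the blow-up of the diagonal in $\PP^4\times\PP^4$. With $\xi=\ev_0^*H$ and $\xi'=\ev_\infty^*H$ we have $H_j=(5-j)\xi+j\xi'$, and
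\[
H_1H_2H_3H_4=24\,\xi^4+154\,\xi^3\xi'+269\,\xi^2\xi'^2+154\,\xi\xi'^3+24\,\xi'^4 .
\]
Comparing the coefficients of $t$ in the two product formulas gives
\[
n_1=25\,(269-154)=2875 .
\]
In degree two we can use the formulas in the other direction. The known values $\log(q/t)=770t+717825t^2+\cdots$ and $n_2=609250$ give the second row of the following table.
\[
\begin{array}{c|ccc}
e&\nu_e^{(0)}&\nu_e^{(1)}&\nu_e^{(2)}\\\hline
1&24&154&269\\
2&11328&143488&329518
\end{array}
\]

\end{document}
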